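\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Small multi-dimensional plasma waves without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Vlasov-Poisson system with immobile ions on a periodic box of dimension $d\geq2$. First, arbitrarily close to any homogeneous equilibrium in $W^{s,p}$ $(s<\frac1p)$, we construct travelling waves whose potential is, to leading order, a prescribed finite sum of cosines with pairwise non-parallel wave vectors. These waves need not have any continuous symmetry. Locally their potentials approximate every smooth shape, and their particle orbits can be chaotic. Second, for $d=2$ we obtain such waves with Lipschitz distribution functions and for all $s<1+\frac1p$, the range known for one-dimensional BGK waves. This answers a question of Lin and Zeng on steady states that are not of BGK type. The distribution functions are assembled from KAM tori, with weights that cancel the loss of derivatives caused by small divisors.
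\end{abstract}

\section{Introduction}

Electrons moving without collisions through a uniform background of ions obey the Vlasov-Poisson system
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf-\nabla_xU\cdot\nabla_vf=0,\qquad
-\Delta U=\rho-1,\qquad \rho=\int_{\R^d}f\,dv .
\end{equation}
Here $f\geq0$, and $U$ is the potential energy of an electron, so the electric field is $\nabla U$. The variable $x$ lies in a box $\T^d$ with periods $T_1,\dots,T_d$. We normalize $dx$ to have mass one and write $\Lambda=\prod_i\frac{2\pi}{T_i}\mathbf Z$ for the lattice of wave vectors.

Near a Penrose stable homogeneous equilibrium, small analytic or Gevrey perturbations undergo nonlinear Landau damping \cite{MV,BMM}. At low regularity damping is obstructed by the waves of Bernstein, Greene and Kruskal \cite{BGK}. Lin and Zeng \cite{LZ1,LZ2} found BGK waves in every $W^{s,p}$ $(s<1+\frac1p)$ neighborhood of a homogeneous equilibrium. They also ruled out nontrivial invariant structures near stable equilibria in weighted $H^s$ spaces with $s>\frac32$. One-dimensional travelling waves are studied further in \cite{STZ}, and one-dimensional quasi-periodic electron layers are constructed in \cite{FR}.

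All these waves depend on a single space variable. For $d=2,3$, a steady state that is a function of the particle energy
\[
H=\tfrac12|v|^2+U(x)
\]
has no electric field (\cite{NB} and \cite[Proposition 2.1]{LZ2}). Lin and Zeng asked whether steady states of other types can be constructed or excluded \cite[Remark 2.1]{LZ2}. The published multi-dimensional examples known to us, such as the radial holes of \cite{NB,NBS}, use a symmetry to obtain a further integral of the particle motion. A general potential has no such integral. We show that none is needed.

Let $\mathcal M=(2\pi)^{-d/2}e^{-|v|^2/2}$, and for $1<p<\infty$, $s\geq0$ put
\[
\|f\|_*=\iint(1+|v|^2)|f|\,dx\,dv+\|f\|_{W^{s,p}(\T^d\times\R^d)} .
\]
By a \emph{pattern} we mean a function
\begin{equation}\label{pattern}
\psi(x)=\sum_{j=1}^Ja_j\cos(k_j\cdot x),\qquad a_j\in\R\setminus\{0\},
\end{equation}
where $k_1,\dots,k_J\in\Lambda\setminus\{0\}$ are pairwise non-parallel. The Vlasov equation is understood in the sense of distributions.

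\begin{theorem}\label{thm1}
Let $d\geq2$, $1<p<\infty$, $0\leq s<\frac1p$, and let $f_0\in W^{s,p}(\R^d)$ satisfy
\begin{equation}\label{f0}
f_0\geq0,\qquad\int f_0\,dv=1,\qquad\int|v|^2f_0\,dv<\infty .
\end{equation}
Fix a box, a speed $c\in\R^d$, a pattern $\psi$, an integer $n\geq2$ and $\kappa>0$. For every sufficiently small $\varepsilon>0$, the system \eqref{vp} has a travelling wave solution $\big(f_\varepsilon(x-ct,v),U_\varepsilon(x-ct)\big)$ with $0\leq f_\varepsilon\in L^\infty$ and
\begin{equation}\label{main}
\|f_\varepsilon-f_0\|_*<\kappa,\qquad
\|\varepsilon^{-1}U_\varepsilon-\psi\|_{C^n(\T^d)}<\kappa .
\end{equation}
The Fourier coefficients of $U_\varepsilon$ and $\varepsilon\psi$ agree at every $\pm k_j$. If $f_0=\mathcal M$ and $c=0$, one can also require $\|f_\varepsilon-\mathcal M\|_{L^\infty}<\kappa$.
\end{theorem}

The number $J$ is arbitrary, and no non-resonance condition is imposed on the box or on the $k_j$. If the $k_j$ span $\R^d$, the wave depends on all $d$ variables. If two of them are not orthogonal, $U_\varepsilon$ is not a sum of one-dimensional potentials in orthogonal directions. In the plane we reach the whole range of regularity of \cite{LZ2}.

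\begin{theorem}\label{thm2}
For $d=2$, Theorem \ref{thm1} holds for all $0\leq s<1+\frac1p$, with $f_\varepsilon$ Lipschitz. If $f_0=\mathcal M$ and $c=0$, one can also require $\|f_\varepsilon-\mathcal M\|_{W^{1,\infty}}<\kappa$.
\end{theorem}

For $p=2$ the exponent $\frac32$ is the one above which \cite[Theorem 1.2]{LZ2} excludes all nontrivial invariant structures near stable equilibria in weighted spaces. The next statement shows that the local shape of the potential is unconstrained.

\begin{corollary}\label{cor}
Let $f_0$, the box, $c$, $n$ and $\kappa$ be as in Theorem \ref{thm1} or \ref{thm2}, and let $W$ be any smooth function on the closed unit ball $\bar B_1\subset\R^d$. There are $x_0$ and $\lambda>0$ such that, for all small $\varepsilon$, some travelling wave with speed $c$ satisfies $\|f_\varepsilon-f_0\|_*<\kappa$ and
\[
\|\varepsilon^{-1}U_\varepsilon(x_0+\cdot/\lambda)-W\|_{C^n(\bar B_1)}<\kappa .
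\]
\end{corollary}

Take for $W$ a potential having a hyperbolic periodic orbit with a homoclinic orbit that is transverse within the energy level. This property survives $C^2$ perturbations and rescaling. Hence every homogeneous equilibrium is a limit of exact waves whose particle motion contains a horseshoe.

Our waves have small amplitude, and we prove nothing about their stability. For $d\geq3$ we do not know whether the range $s<\frac1p$ can be enlarged for general patterns. The theorems do not concern Landau damping in Sobolev spaces of high order.

We now describe the method. For a small smooth $U$, most particles move on KAM tori labelled by Diophantine frequencies $\omega$. Any weight $F(\omega)$ on these tori gives a solution of the Vlasov equation. The difficulty is the Poisson equation. The spatial density of one torus is
\[
1+\sum_{k\neq0}\frac{|k|^2}{(k\cdot\omega)^2}\,\hat U_ke^{ik\cdot x}+\cdots .
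\]
When this is averaged over a Diophantine set with a positive weight, it loses more derivatives than $\Delta^{-1}$ gains. We therefore insert into each resonance gap a very thin layer of tori with a very small signed weight. The layer cancels the double pole locally along the resonant hyperplane. Velocity averaging then gives a net gain of regularity. The same layers let us tune the dispersion relation in each direction separately, and a set-valued fixed point theorem finishes the construction.

Several ideas are borrowed. Fitting a distribution function to a potential goes back to \cite{BGK}, and superposing orbits for this purpose to Schwarzschild \cite{Sch}. Tuning the dispersion relation by a small change near a resonant velocity is the device of \cite{LZ1,LZ2}. Profiles that are flat across all resonances, as in Section \ref{sec2d}, were proposed by Grad \cite{Gr} for magnetohydrostatics; see \cite{BL} for equilibria with stepped pressure. In Section \ref{secdensity} we use the reduction of the linearized torus equation from \cite{SZ}, a splitting of frequencies in the spirit of \cite{AS}, and the averaging lemma of \cite{DL}.

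In Section \ref{secexist} we deduce Theorem \ref{thm1} and Corollary \ref{cor} from two propositions, which are proved in Sections \ref{secweight} and \ref{secdensity}. Section \ref{sec2d} contains the proof of Theorem \ref{thm2}. We write $A\lesssim B$ for $A\leq CB$, $\langle z\rangle=(1+z^2)^{1/2}$, and $B_R$ for a ball centered at the origin.

\section{Existence of multi-dimensional waves in $W^{s,p}$ $(s<\frac1p)$}\label{secexist}

By the Galilean transformation $v\mapsto v-c$ it suffices to treat $c=0$. So we look for solutions of
\begin{equation}\label{steady}
v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0
\end{equation}
with $-\Delta U=\rho-1$. Given $R\geq1$, $0<\gamma<1$ and $\tau_*>d-1$, let
\[
\mathcal D=\{\omega\in\bar B_{R+1}:\ |k\cdot\omega|\geq\gamma|k|^{-\tau_*}\text{ for all }k\in\Lambda\setminus\{0\}\},
\]
and write $D=\omega\cdot\nabla_\theta$ for $\theta\in\T^d$. We use the following form of the KAM theorem.

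\begin{lemma}[P\"oschel \cite{P}]\label{kam}
There is $L=L(d,\tau_*)$ with the following property. Let $r\geq2L$ be an integer. If $\|U\|_{H^r}$ is small enough, there is a map $u:\T^d\times\R^d\to\R^d$, vanishing for $\omega$ outside a fixed ball, such that
\[
\sup_\omega\|\partial_\omega^\beta u(\cdot,\omega)\|_{H^{r-L}}\leq C\|U\|_{H^r}\quad(|\beta|\leq3),
\]
and
\[
D^2u=-\nabla U(\theta+u)\qquad\text{for }\omega\in\mathcal D .
\]
The threshold and $C$ depend only on the box and on $R,\gamma,\tau_*,r$.
\end{lemma}

This is \cite[Theorem A]{P} applied to $H$, with $\gamma$ fixed. The map $\theta+u$ is the $x$-component of the Whitney extended conjugacy, cut off in $\omega$. The number $L$ absorbs the fixed loss in that theorem, the cost of three $\omega$-derivatives, and the Sobolev embedding. We put
\[
h=\theta+u,\qquad\Phi(\theta,\omega)=(\theta+u,\ \omega+Du).
\]
Then $\Phi$ is a diffeomorphism of $\T^d\times\R^d$ within $O(\|U\|_{H^r})$ of the identity in $C^2$. For $\omega\in\mathcal D$, the curves $t\mapsto\Phi(\theta+t\omega,\omega)$ are particle orbits. So if $F$ is bounded and supported in $\mathcal D$, the function
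\begin{equation}\label{fF}
f_F=\Big(\frac{F(\omega)}{\det\nabla\Phi}\Big)\circ\Phi^{-1}
\end{equation}
solves \eqref{steady}: it is the density of the invariant measure $\Phi_*(F\,d\theta\,d\omega)$. Its spatial density $\rho_F$ satisfies
\begin{equation}\label{rhoF}
\int\rho_F\,\zeta\,dx=\int F(\omega)\int\zeta(h(\theta,\omega))\,d\theta\,d\omega
\end{equation}
for every test function $\zeta$.

Let $\mathcal P$ contain one primitive vector of $\Lambda$ from each lattice line through the origin, and write $\check k=k/|k|$. Fix $\alpha\in(sp,1)$, and fix $\tau\geq12(d+1)$ with $\tau(1-\alpha)>d$. For a large parameter $\Gamma$ and $k\in\mathcal P$, put
\begin{equation}\label{scales}
\delta_k=(\Gamma|k|)^{-\tau},\qquad\eta_k=\delta_k^\sigma,\qquad\sigma=16\tau,
\end{equation}
and let
\[
\mathcal C=\{\omega:\ |\check k\cdot\omega|\geq\delta_k\text{ for all }k\in\mathcal P\}.
\]
Take $\tau_*=\sigma\tau$, and take $\gamma=\gamma(\Gamma)$ so small that $\mathcal D$ contains every $\omega\in\bar B_{R+1}$ with $|\check k\cdot\omega|\geq\eta_k$ for all $k\in\mathcal P$. For $F$ supported in $\mathcal D$ and $k\neq0$, define
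\[
m_k(F)=\int\frac{F(\omega)}{(\check k\cdot\omega)^2}\,d\omega .
\]
This number depends only on the line spanned by $k$.

\begin{proposition}\label{weight}
Let $G\in C_0^\infty(B_R)$, and let $\mu=(\mu_k)_{k\in\mathcal P}$ be real numbers vanishing outside a fixed finite set. For large $\Gamma$ there is a bounded function $F$, supported in $\mathcal D$ and linear in $(G,\mu)$, with these properties.

(i) As $\Gamma\to\infty$, $F\to G$ in $L^1\cap W^{s,p}$ and $F-G\one_{\mathcal C}\to0$ in $L^\infty$.

(ii) For $k\in\mathcal P$, with $C$ independent of $k$ and $\Gamma$,
\[
|m_k(F)-\mu_k|\leq C\big(\Gamma^{-1}+|k|^{1/2}\one_{|k|\geq\Gamma}\big).
\]

(iii) For $j=1,2$, all $k\in\Lambda$ with $|k|\geq1$, and all $a\in C^2(\R^d)$,
\begin{equation}\label{pole}
\Big|\int\frac{F\,a}{(k\cdot\omega)^j}\,d\omega\Big|\leq C_\Gamma\log(2+|k|)\int_{B_{R+3}}\sum_{|\beta|\leq2}\frac{|\partial^\beta a|}{|k|^{|\beta|}}\,\frac{d\omega}{\langle k\cdot\omega\rangle}.
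\end{equation}
For $j=1$, \eqref{pole} holds for every bounded $F$ supported in $\mathcal D$, with a constant proportional to $\|F\|_{L^\infty}$.
\end{proposition}

Let $\Pi_{>K}$ denote the projection onto the frequencies $|k|>K$.

\begin{proposition}\label{density}
Let $F$ be as in Proposition \ref{weight}, let $r$ be large in terms of $d$ and $\tau_*$, and let $\|U\|_{H^r}$ be small. Then for each fixed $k\neq0$,
\[
(\hat\rho_F)_k=m_k(F)\hat U_k+O(\|U\|_{H^r}^2),
\]
and for all large $K$,
\[
\|\Pi_{>K}\rho_F\|_{H^{r-2}}\leq CK^{-1/5}\|U\|_{H^r},
\]
with $C$ independent of $K$ and $U$.
\end{proposition}

The following lemma will be used for both theorems. It needs no continuity of the tori with respect to $U$.

\begin{lemma}\label{fixed}
Let $r>n+d$. Let $\mathcal S\subset L^2(\T^d\times\R^d)$ be convex, weakly compact and invariant under $x\mapsto-x$, and suppose that its elements satisfy $0\leq f\leq Ce^{-|v|^2/4}$. Let $\mu$ range over a ball in $\R^q$ with center $\mu^*$. Assume that for each even $U$ with mean zero and small $H^r$ norm there are solutions $f^\mu_U\in\mathcal S$ of \eqref{steady}, affine in $\mu$ and of total mass one, whose densities satisfy the following, uniformly in $\mu$.

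(a) For each $k\neq0$, $\hat\rho_k=m_k(\mu)\hat U_k+O(\|U\|_{H^r}^2)$, where $m_k=m_{-k}$ is a real affine function of $\mu$.

(b) $\|\Pi_{>K}\rho\|_{H^{r-2}}\leq CK^{-1/5}\|U\|_{H^r}$ for all large $K$.

(c) The map $\mu\mapsto(m_{k_j}(\mu))_{j\leq J}$ has rank $J$, $m_{k_j}(\mu^*)=|k_j|^2$, and $m_k(\mu^*)\neq|k|^2$ for $k\notin\{0,\pm k_1,\dots,\pm k_J\}$.

Then for all small $\varepsilon$, \eqref{vp} has a steady solution with $f\in\mathcal S$, $\hat U_{\pm k_j}=\varepsilon a_j/2$ and $\|\varepsilon^{-1}U-\psi\|_{C^n}<\kappa$.
\end{lemma}

\begin{proof}
Choose $\kappa'>0$ so that $\|g\|_{H^r}\leq\kappa'$ implies $\|g\|_{C^n}<\kappa$. Let $\mathcal K$ be the set of real even $U$ with mean zero such that
\[
\hat U_{\pm k_j}=\varepsilon a_j/2,\qquad\|U-\varepsilon\psi\|_{H^r}\leq\kappa'\varepsilon .
\]
It is convex and compact in $C^1$. Fix a large $K\geq\max|k_j|$. For $U\in\mathcal K$ and $f\in\mathcal S$, define $U'$ by $\hat U'_k=\hat U_k$ for $k=0,\pm k_j$, and for the other $k$ by
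\[
\hat U'_k=\frac{\hat\rho_k-m_k(\mu^*)\hat U_k}{|k|^2-m_k(\mu^*)}\quad(|k|\leq K),\qquad
\hat U'_k=\frac{\hat\rho_k}{|k|^2}\quad(|k|>K).
\]
Let $\mathcal T(U)$ be the set of those $U'\in\mathcal K$ that arise from some $f\in\mathcal S$ which is even in $x$, has mass one, solves \eqref{steady}, and satisfies $\hat\rho_{k_j}=|k_j|^2\hat U_{k_j}$ for all $j$.

The set $\mathcal T(U)$ is convex. The graph of $\mathcal T$ is closed, because all the conditions pass to the limit when $U_i\to U$ in $C^1$ and $f_i\rightharpoonup f$ in $\mathcal S$.

It remains to see that $\mathcal T(U)$ is not empty. Since $U$ is even, $f(-x,v)$ solves \eqref{steady} whenever $f(x,v)$ does. So we may replace $f^\mu_U$ by its even part in $x$, which preserves (a) and (b) and makes $\hat\rho_k$ real. The equations
\[
\hat\rho_{k_j}/\hat U_{k_j}=|k_j|^2
\]
are affine in $\mu$, and their left sides equal $m_{k_j}(\mu)+O(\varepsilon)$ on the ball. By (c) they have a solution $\mu=\mu^*+O(\varepsilon)$. For this $\mu$, (a) and (b) give
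\[
\|U'-\varepsilon\psi\|_{H^r}\leq C_K\varepsilon^2+CK^{-1/5}\varepsilon .
\]
This is at most $\kappa'\varepsilon$ if first $K$ is large and then $\varepsilon$ is small.

By the Kakutani-Fan-Glicksberg theorem \cite{Gl}, a self-map of a nonempty compact convex set with closed graph and nonempty convex values has a fixed point. So some $U$ belongs to $\mathcal T(U)$. The corresponding $f$ has mass one and satisfies $\hat\rho_k=|k|^2\hat U_k$ for all $k\neq0$, which is the Poisson equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By truncation and mollification, choose $0\leq G\in C_0^\infty(B_R)$ with
\[
\beta_0:=1-\int G>0,\qquad\|G+\beta_0\mathcal M-f_0\|_*<\kappa/4 .
\]
If $f_0=\mathcal M$, take $G=0$. For $\mu\in\R^J$, let $F^\mu$ be given by Proposition \ref{weight}, with the value $\mu_j$ assigned to the line of $k_j$ and the value $0$ to all other lines. Put
\[
\beta(\mu)=1-\int F^\mu,\qquad
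f^\mu_U=\beta(\mu)\frac{e^{-H}}{\iint e^{-H}}+f_{F^\mu}.
\]
This solves \eqref{steady}, is affine in $\mu$, and has mass one. The density of the first term is $\beta(\mu)e^{-U}/\int e^{-U}$. So Proposition \ref{density} gives (a) and (b) of Lemma \ref{fixed}, with
\[
m_k(\mu)=m_k(F^\mu)-\beta(\mu).
\]

As $\Gamma\to\infty$, we have $\beta(\mu)\to\beta_0$ and $m_{k_j}(\mu)\to\mu_j-\beta_0$, locally uniformly in $\mu$. For large $\Gamma$ the rank condition therefore holds, and there is $\mu^*$, bounded uniformly in $\Gamma$, with $m_{k_j}(\mu^*)=|k_j|^2$. If $k$ is parallel to $k_j$ and $k\neq\pm k_j$, then $m_k(\mu^*)=|k_j|^2\neq|k|^2$. If $k$ is parallel to no $k_j$, then $m_k(\mu^*)<|k|^2$ for large $\Gamma$, by Proposition \ref{weight}(ii). This proves (c).

By Proposition \ref{weight}(i) we can fix $\Gamma$ so large that also, for $|\mu-\mu^*|\leq1$,
\[
\|\beta(\mu)\mathcal M+F^\mu-f_0\|_*<\kappa/3,\qquad
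F^\mu\geq-\tfrac14\beta(\mu)\min_{\bar B_{R+2}}\mathcal M .
\]
Then fix $r$. As $\|U\|_{H^r}\to0$, we have $\Phi\to\mathrm{id}$ in $C^2$. Composition with $\Phi^{-1}$ and multiplication by the Jacobian are uniformly bounded on $W^{s,p}$ and $L^1$, so by density $f^\mu_U\to\beta(\mu)\mathcal M+F^\mu$ in $\|\cdot\|_*$. Thus for small $U$ and a suitable $C$, the function $f^\mu_U$ lies in
\[
\mathcal S=\{0\leq f\leq Ce^{-|v|^2/4},\ \|f-f_0\|_*\leq\kappa/2\}.
\]
If $G=0$, then $\|F^\mu\|_{L^\infty}\to0$ as $\Gamma\to\infty$, and we may add the condition $\|f-\mathcal M\|_{L^\infty}\leq\kappa/2$ to $\mathcal S$. Lemma \ref{fixed} now gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $|y_0|=2$, and extend $W(y-y_0)$ to an even function in $C_0^\infty(\R^d)$. Its Fourier integral is approximated in $C^n(\bar B_3)$ by finite sums $\sum a_j\cos(\xi_j\cdot y)$. After a small perturbation, the $a_j$ are nonzero and the $\xi_j$ are nonzero, pairwise non-parallel, and in $\lambda^{-1}\Lambda$ for a large $\lambda$. Apply the theorem with $k_j=\lambda\xi_j$ and a smaller $\kappa$, and put $x_0=y_0/\lambda$.
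\end{proof}

\section{Weights on Diophantine frequencies}\label{secweight}

In this section we prove Proposition \ref{weight}. Until Step 5, $k$ and $l$ range over $\mathcal P$ and constants are independent of $\Gamma$. Put $b=\|G\|_{L^\infty}+\sum|\mu_k|$. For a given $k$, write $\omega=\omega'+z\check k$ with $\omega'\in k^\perp$, and define
\[
I_kS(\omega')=\int_\R S(\omega'+z\check k)\,\frac{dz}{z^2}.
\]
Thus $m_k(F)=\int_{k^\perp}I_kF$. The aim is to make $I_kF$ small in a weak sense.

\medskip\noindent\emph{Step 1: room for the layers.}
Tile $k^\perp$ by cubes $Q$ of side $\delta_k^2$. For $l\neq k$ put
\[
Q^*=\{\omega'\in Q,\ 2\eta_k\leq z\leq3\eta_k\},\qquad
Z_{k,l}=\{|\check l\cdot\omega|<\eta_l+\min(\delta_l,\delta_k^3)\}.
\]
Call $Q$ \emph{bad} if $Q^*$ meets $Z_{k,l}$ for some $l$ with $\eta_l>\delta_k^3$, and \emph{good} otherwise. The inequality $\eta_l>\delta_k^3$ means $(\Gamma|l|)^\sigma<(\Gamma|k|)^3$. Hence, for large $\Gamma$,
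\begin{equation}\label{badlarge}
\text{bad cubes occur only if }|k|\geq\Gamma .
\end{equation}
In particular there are none when $\mu_k\neq0$.

For a good cube let $A_Q=Q^*\setminus\bigcup_{l\neq k}Z_{k,l}$. We claim that
\begin{equation}\label{half}
|A_Q|\geq\tfrac12|Q^*| .
\end{equation}
Only those $l$ with $\eta_l\leq\delta_k^3$ matter, and for them $Z_{k,l}$ has width at most $4\min(\delta_l,\delta_k^3)\leq4\delta_l^{1/6}\delta_k^{5/2}$. Since $k$ and $l$ are non-parallel lattice vectors,
\begin{equation}\label{angle}
|\sin\angle(k,l)|\gtrsim(|k||l|)^{-1}.
\end{equation}
So the fraction of $Q^*$ that is removed is at most
\[
C\sum_l\frac{|k||l|\,\delta_l^{1/6}\delta_k^{5/2}}{\delta_k^2}\lesssim|k|\,\delta_k^{1/2},
\]
which is less than $\frac12$ for large $\Gamma$.

\medskip\noindent\emph{Step 2: definition of $F$.}
Let $\chi_k$ be the indicator of the unit ball of $k^\perp$, normalized to have integral one. By induction on $|k|$ define
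\[
S_k=G\one_{\mathcal C}+\sum_{l:\ \delta_l^3\geq\delta_k}F_l,\qquad
F_k=\sum_{Q\text{ good}}c_Q\one_{A_Q},
\]
where $c_Q$ is determined by
\begin{equation}\label{match}
\int_QI_k(S_k+F_k)\,d\omega'=\mu_k\int_Q\chi_k\,d\omega' .
\end{equation}
The sum in $S_k$ involves only $|l|<|k|$, so the definition is not circular. Each $F_l$ in that sum vanishes on $Z_{l,k}$, which contains $\{|z|<\delta_k\}$. Therefore $S_k=0$ for $|z|<\delta_k$, and $|I_kS_k|\leq2\|S_k\|_{L^\infty}/\delta_k$. By \eqref{half},
\[
\int_{A_Q}z^{-2}\,d\omega\geq\frac{|Q|}{18\eta_k}.
\]
Since $\sum\eta_k/\delta_k\to0$ as $\Gamma\to\infty$, induction gives
\begin{equation}\label{amp}
\|S_k\|_{L^\infty}\leq2b,\qquad\|F_k\|_{L^\infty}\lesssim b\,\eta_k/\delta_k .
\end{equation}
We set
\[
F=G\one_{\mathcal C}+\sum_kF_k .
\]
It is linear in $(G,\mu)$ and vanishes wherever $|\check k\cdot\omega|<\eta_k$ for some $k$. Step $k$ increases the radius of the support by at most $C\delta_k^2$. So $F$ is supported in $B_{R+1}$, and hence in $\mathcal D$.

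We shall also need the bound, valid for every $l$,
\begin{equation}\label{envelope}
|G\one_{\mathcal C}|+\sum_k|F_k|\lesssim b\,\frac{(|\check l\cdot\omega|-\eta_l)_+}{\delta_l}.
\end{equation}
To prove it, let $y=|\check l\cdot\omega|-\eta_l$. For $y\geq\delta_l/2$ it follows from \eqref{amp}. For $y<\delta_l/2$ the first term vanishes, and $F_l(\omega)\neq0$ requires $y\geq\eta_l$, in which case $|F_l|\lesssim by/\delta_l$. For $k\neq l$, $F_k(\omega)\neq0$ requires $y\geq\delta_k^3$, in which case $|F_k|\lesssim by\,\delta_k^{\sigma-4}$. Summing over $k$ gives \eqref{envelope}.

\medskip\noindent\emph{Step 3: structure of $I_kF$, and proof of (ii).}
We claim that
\begin{equation}\label{split}
I_kF=\mu_k\chi_k+p_k+q_k,
\end{equation}
where $p_k$ and $q_k$ are supported in $B_{R+1}$, $p_k$ has mean zero on every cube $Q$, and
\[
|p_k|\lesssim b/\delta_k,\qquad|q_k|\lesssim b\big(\Gamma^{-1}+|k|^{1/2}\one_{|k|\geq\Gamma}\big).
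\]
Take $p_k=I_k(S_k+F_k)-\mu_k\chi_k$ on good cubes and $p_k=0$ on bad ones. Its properties follow from \eqref{match} and \eqref{amp}. The remainder $q_k$ has two parts.

The first part comes from the $F_l$ with $l\neq k$ and $\delta_l^3<\delta_k$. Such an $F_l$ vanishes for $|z|<\delta_l^3$. So their total contribution is at most $Cb\sum_l\delta_l^{\sigma-4}\lesssim b\,\Gamma^{-1}$.

The second part is $I_kS_k$ on a bad cube $Q$. Let $l$ be as in the definition of a bad cube. Some point of $Q^*$ satisfies $|\check l\cdot\omega|<\eta_l+\delta_k^3$. Hence $|\check l\cdot(\omega'+z\check k)|-\eta_l\leq2|z|$ for $\omega'\in Q$ and $|z|\geq\delta_k$. Using \eqref{envelope}, then $\delta_l>\delta_k^{3/\sigma}$, then \eqref{badlarge}, we get
\[
|I_kS_k|\lesssim\frac b{\delta_l}\int_{\delta_k}^{R+1}\frac{dz}z\lesssim b\,\delta_k^{-4/\sigma}=b\,(\Gamma|k|)^{1/4}\leq b\,|k|^{1/2}.
\]
This proves \eqref{split}. Integrating it over $k^\perp$ gives (ii).

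\medskip\noindent\emph{Step 4: proof of (i).}
The convergence in $L^1$ and $L^\infty$ follows from \eqref{amp} and $\sum\delta_k\to0$. Put
\[
[g]_\alpha=\sup_{y\neq0}|y|^{-\alpha}\|g(\cdot+y)-g\|_{L^1}.
\]
In a fixed ball, the indicator of a slab of width $\delta$ has $[\,\cdot\,]_\alpha\lesssim\delta^{1-\alpha}$, and this seminorm is subadditive under unions. Hence $[G\one_{\mathcal C}-G]_\alpha\lesssim\sum\delta_k^{1-\alpha}\to0$.

Next, $F_k$ is the product of two factors. One is $\sum c_Q\one_{Q^*}$, whose $BV$ norm is $O(b\eta_k/\delta_k)$. The other is the indicator of the complement of the slabs $Z_{k,l}$, which have widths at most $4\delta_l$. So $[F_k]_\alpha\lesssim b\eta_k/\delta_k$, and therefore $[F-G]_\alpha\to0$. Finally,
\begin{equation}\label{besov}
\|g(\cdot+y)-g\|_{L^p}^p\leq(2\|g\|_{L^\infty})^{p-1}[g]_\alpha|y|^\alpha .
\end{equation}
Thus $F\to G$ in the Besov space $B^{\alpha/p}_{p,\infty}$, which embeds in $W^{s,p}$ because $s<\alpha/p$.

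\medskip\noindent\emph{Step 5: proof of (iii).}
Now $k\in\Lambda$ is arbitrary with $N=|k|\geq1$, and constants may depend on $\Gamma$. We use the coordinates and the decomposition \eqref{split} of the primitive vector parallel to $k$, so that $k\cdot\omega=\pm Nz$. Let $\mathcal I$ be the integral on the right of \eqref{pole}. The one-dimensional Sobolev inequality on $|z|\leq1/N$ gives
\begin{equation}\label{trace}
\int_{|\omega'|\leq R+2}\ \sup_{|z|\leq1/N}\big(|a|+N^{-1}|\nabla a|\big)\,d\omega'\lesssim N\mathcal I .
\end{equation}
On $\mathcal D$ we have $|z|\geq\gamma N^{-\tau_*-1}$. So the integral of $1/|z|$ over the relevant part of $\{|z|\leq1/N\}$ is $O(\log(2+N))$.

For $j=1$, the region $|z|\geq1/N$ contributes $O(\mathcal I)$. The region $|z|\leq1/N$ contributes $O(\mathcal I\log(2+N))$ by \eqref{trace}. Only the size and the support of $F$ were used here.

For $j=2$, write
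\[
\int\frac{Fa}{z^2}\,d\omega=\int I_kF(\omega')\,a(\omega',0)\,d\omega'+\int F\,\frac{a(\omega',z)-a(\omega',0)}{z^2}\,d\omega .
\]
In the first integral, $\mu_k\chi_k+q_k$ contributes $O(N^{3/2}\mathcal I)$ by \eqref{trace}. By the Poincar\'e inequality on each cube, $p_k$ contributes at most
\[
C\delta_k^{-1}\delta_k^2\int_{|\omega'|\leq R+2}|\nabla a(\omega',0)|\,d\omega'\lesssim N^2\mathcal I .
\]
In the second integral, the region $|z|\leq1/N$ contributes $O(N^2\mathcal I\log(2+N))$ by the mean value theorem and \eqref{trace}. The region $|z|\geq1/N$ contributes $O(N^2\mathcal I)$, on estimating the two terms of the numerator separately. Dividing by $N^2$ gives \eqref{pole}. This completes the proof of Proposition \ref{weight}. \qed

\section{Regularity of the density}\label{secdensity}

In this section we prove Proposition \ref{density}. Write $\varepsilon=\|U\|_{H^r}$. Constants may depend on $\Gamma$, $F$ and $r$, but not on $U$ or $\omega$.

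Fix $k\neq0$ and $\omega\in\mathcal D$. The equation in Lemma \ref{kam} gives
\begin{equation}\label{uhat}
\hat u_k=\frac{ik\,\hat U_k}{(k\cdot\omega)^2}+O(\varepsilon^2).
\end{equation}
Therefore
\[
\int e^{-ik\cdot h}\,d\theta=-ik\cdot\hat u_k+O(\varepsilon^2)=\frac{\hat U_k}{(\check k\cdot\omega)^2}+O(\varepsilon^2),
\]
and the first assertion follows from \eqref{rhoF}.

For the second, let $N$ be large, and let $\zeta$ be a real function with $\|\zeta\|_{L^2}=1$ and spectrum in $N\leq|k|<2N$. We shall prove
\begin{equation}\label{goal}
\Big|\int\rho_F\,\zeta\,dx\Big|\lesssim\varepsilon N^{2-r-1/5},
\end{equation}
with a constant independent of $N$. Summation over $N=2^iK$ then finishes the proof.

\medskip\noindent\emph{Step 1: splitting of frequencies.}
Let $N_1=N^{3/4}$. For a function $g$ on $\T^d$, let $g^\flat$ be its part with frequencies $|k|\leq N_1$, and let $g^\sharp=g-g^\flat$. Put
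\[
h^\flat=\theta+u^\flat,\qquad A=\nabla_\theta h^\flat,\qquad P=A^TA,\qquad w=A^{-1}u^\sharp .
\]
Call a quantity \emph{negligible} if it is $O(\varepsilon N^{C_0-3r/2})$, where $C_0$ depends only on $d$ and $\tau_*$ and may increase from line to line. We take $r$ so large that, at the end, negligible terms are $O(\varepsilon N^{-r})$. By Lemma \ref{kam}, $\|u^\sharp\|_{C^3}\lesssim\varepsilon N_1^{C_0-r}$. So $\|u^\sharp\|_{C^3}^2$ is negligible. For $\omega\in\mathcal D$, applying $D^{-1}$ at frequencies comparable to $N$ costs a factor $O(N^{\tau_*})$, which preserves negligibility.

Call a function $g$ \emph{slow} if $\|g\|_{C^j}\leq C_jN_1^j$ for all $j\geq0$. Products of slow functions are slow. The functions $A$ and $P^{-1}$ are slow, and so are $\varepsilon^{-1}u^\flat$, $\varepsilon^{-1}D^2u^\flat$ and $\varepsilon^{-1}\nabla U^\flat\circ h^\flat$.

Let $k,l\in\Lambda$ satisfy $\max(|k|,|l|)\geq N/8$ and $\min(|k|,|l|)\leq\frac12\max(|k|,|l|)$. For slow $g$ and every $Q$,
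\begin{equation}\label{nonstat}
\Big|\int g\,e^{i(l\cdot h^\flat-k\cdot\theta)}\,d\theta\Big|\leq C_Q(|k|+|l|)^{-Q}.
\end{equation}
Indeed, the gradient of the phase has size at least $\frac14\max(|k|,|l|)$. So each integration by parts gains a factor $CN_1/\max(|k|,|l|)\lesssim\max(|k|,|l|)^{-1/4}$. The same bound holds with $h^\flat$ replaced by $\theta+\lambda u^\flat$ for $0\leq\lambda\leq1$. The case $l=0$ shows that slow functions have rapidly decaying Fourier coefficients for $|k|\geq N/8$.

Let $\Pi$ and $\Pi'$ be the projections onto $N/2\leq|k|\leq4N$ and $N/4\leq|k|\leq8N$. Let $U_N$ be the part of $U$ with $N/8\leq|k|\leq16N$. Define, for all $\omega$,
\[
X=\Pi\nabla_\theta(\zeta\circ h^\flat),\qquad Y=\Pi'\nabla_\theta(U_N\circ h^\flat).
\]

\medskip\noindent\emph{Step 2: the equation for $w$.}
Let $\omega\in\mathcal D$. Put
\[
e=D^2u^\flat+\nabla U(h^\flat),\qquad\mathcal L=D^2+\nabla^2U(h^\flat).
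\]
The torus equation gives $\|e\|_{C^1}\lesssim\|u^\sharp\|_{C^3}$ and $\mathcal Lu^\sharp=-e+O(|u^\sharp|^2)$. Differentiating the definition of $e$ gives $\mathcal LA=\nabla e$. A direct computation yields
\begin{equation}\label{reduce}
A^T\mathcal L(Aw)=D(P\,Dw)+\big(A^TDA-(DA)^TA\big)Dw+A^T(\nabla e)w .
\end{equation}

The matrix in parentheses vanishes when $A$ is replaced by $\nabla h$. To see this, note that $D^2\nabla h=-\nabla^2U(h)\nabla h$ and that $\nabla^2U$ is symmetric. So the matrix is annihilated by $D$, and is constant. Its entries are $\partial_j(\partial_ih\cdot Du)-\partial_i(\partial_jh\cdot Du)$, which have mean zero.

Hence in \eqref{reduce} this matrix is $O(\|u^\sharp\|_{C^2})$, and the last two terms are negligible. Up to negligible terms,
\[
D(P\,Dw)=-A^Te=-A^T\big(D^2u^\flat+\nabla U^\flat(h^\flat)\big)-\nabla_\theta(U^\sharp\circ h^\flat).
\]
The first term on the right is $\varepsilon$ times a slow function, so its image under $\Pi'$ is negligible. In the second, \eqref{nonstat} lets us replace $U^\sharp$ by $U_N$ after applying $\Pi'$. We conclude that, in $L^2$,
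\begin{equation}\label{weq}
\Pi'(P\,Dw)=-D^{-1}Y+\text{negligible}.
\end{equation}

\medskip\noindent\emph{Step 3: the density of one torus.}
By Taylor's formula,
\[
\int\zeta(h)\,d\theta=\int\zeta(h^\flat)\,d\theta+\int\nabla_\theta(\zeta\circ h^\flat)\cdot w\,d\theta+\text{negligible}.
\]
The first integral on the right equals $\int_0^1\int\nabla\zeta(\theta+\lambda u^\flat)\cdot u^\flat\,d\theta\,d\lambda$, and is negligible by \eqref{nonstat}. In the second, \eqref{nonstat} lets us replace $\nabla_\theta(\zeta\circ h^\flat)$ by $X$. Moreover
\[
\int X\cdot w=-\int(P^{-1}D^{-1}X)\cdot(P\,Dw).
\]
Since $P^{-1}$ is slow, $(1-\Pi')(P^{-1}D^{-1}X)=O(N^{-Q})$ in $L^2$ for every $Q$. So \eqref{weq} gives
\begin{equation}\label{response}
\int\zeta(h)\,d\theta=\int D^{-1}X\cdot P^{-1}D^{-1}Y\,d\theta+\text{negligible}.
\end{equation}

Next we remove the variable coefficient from the most singular term. Let $\bar P(\omega)$ be the mean of $P^{-1}$. Let $\chi_*$ be smooth, equal to $0$ near the origin and to $1$ outside $(-1,1)$. Define a matrix function $B$ with mean zero by
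\[
\hat B_k=\chi_*\big(\gamma^{-1}|k|^{\tau_*}k\cdot\omega\big)\,\frac{\widehat{(P^{-1})}_k}{ik\cdot\omega}.
\]
Then $P^{-1}=\bar P+DB$ for $\omega\in\mathcal D$. For $|\beta|\leq2$, the functions $\partial_\omega^\beta P^{-1}$ are bounded in $H^{r-L-1}$. As $r$ is large, $\partial^\beta_\omega\bar P$ and $\partial^\beta_\omega B$ are bounded uniformly in $\theta$, $\omega$ and $N$. After an integration by parts, the integral on the right of \eqref{response} becomes
\[
\int D^{-1}X\cdot\bar PD^{-1}Y-\int X\cdot BD^{-1}Y-\int D^{-1}X\cdot BY .
\]
By Parseval's identity, this equals
\begin{equation}\label{poles}
\sum_{N/4\leq|k|\leq8N}\Big(\frac{a_k(\omega)}{(k\cdot\omega)^2}+\frac{a'_k(\omega)}{k\cdot\omega}\Big),
\end{equation}
where
\[
a_k=\overline{\hat X_k}\cdot\bar P\hat Y_k,\qquad
a'_k=i\,\overline{\widehat{(B^TX)}_k}\cdot\hat Y_k-i\,\overline{\hat X_k}\cdot\widehat{(BY)}_k .
\]
These coefficients are defined and $C^2$ for all $\omega$, and each product contains a factor $\hat X_k$ or $\hat Y_k$.

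\medskip\noindent\emph{Step 4: velocity averaging.}
Let $\|\cdot\|$ be the norm of $L^2(\T^d\times B_{R+3})$. Suppose that $g(x)$ has spectrum in $|k|\geq N/8$, and that $a(\theta,\omega)$ and $\nabla_\theta a$ are bounded. We claim that
\begin{equation}\label{gain}
\big\|\langle D\rangle^{-1}(a\;g\circ h^\flat)\big\|\lesssim N^{-1/4}\|g\|_{L^2},
\end{equation}
where $\langle D\rangle^{-1}$ is the Fourier multiplier $\langle k\cdot\omega\rangle^{-1}$.

By duality, it suffices to bound $\iint aZ\,g(h^\flat)\,d\theta\,d\omega$ for $Z$ supported in $\T^d\times B_{R+3}$ with $\|Z\|+\|DZ\|\leq1$. The map $\Phi^\flat=(h^\flat,\omega+Du^\flat)$ is a diffeomorphism close to the identity in $C^1$. It carries $D$ to $v\cdot\nabla_x+\mathfrak b\cdot\nabla_v$, where $\mathfrak b=D^2u^\flat\circ(\Phi^\flat)^{-1}$ is bounded. Let $\phi$ and $\phi_1$ be the densities of the images under $\Phi^\flat$ of $aZ\,d\theta\,d\omega$ and $D(aZ)\,d\theta\,d\omega$. They are bounded in $L^2$, have bounded support in $v$, and satisfy
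\[
v\cdot\nabla_x\phi=\phi_1-\nabla_v\cdot(\mathfrak b\phi).
\]
The averaging lemma \cite{DL} shows that $\int\phi\,dv$ is bounded in $H^{1/4}(\T^d)$. For completeness we recall why. Split $\int\hat\phi_k\,dv$ by a smooth cut-off at $|k\cdot v|=\lambda$. Use the Cauchy-Schwarz inequality inside, and the equation with an integration by parts in $v$ outside. This gives the factor $(\lambda/|k|)^{1/2}(1+\lambda^{-1}+|k|\lambda^{-2})$, and one takes $\lambda=|k|^{1/2}$. Since
\[
\iint aZ\,g(h^\flat)\,d\theta\,d\omega=\int g(x)\int\phi\,dv\,dx,
\]
the claim \eqref{gain} follows.

For $|\beta|\leq2$, the function $\partial_\omega^\beta(g\circ h^\flat)$ is a sum of terms $a\,(\partial^{\beta'}g)\circ h^\flat$ with $|\beta'|\leq|\beta|$ and $a$ as above. Also $\|U_N\|_{L^2}\lesssim\varepsilon N^{-r}$. Therefore
\begin{equation}\label{XY}
\begin{aligned}
\|\partial^\beta_\omega X\|+N^{1/4}\|\langle D\rangle^{-1}\partial^\beta_\omega X\|&\lesssim N^{1+|\beta|},\\
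\|\partial^\beta_\omega Y\|+N^{1/4}\|\langle D\rangle^{-1}\partial^\beta_\omega Y\|&\lesssim\varepsilon N^{1+|\beta|-r}.
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Integrate \eqref{poles} against $F$, and apply \eqref{pole} to each term. Then use the Cauchy-Schwarz inequality in $(k,\omega)$, placing the weight $\langle k\cdot\omega\rangle^{-1}$ on a factor $\partial^\beta_\omega\hat X_k$ or $\partial^\beta_\omega\hat Y_k$. By \eqref{rhoF}, \eqref{response} and \eqref{XY},
\[
\Big|\int\rho_F\,\zeta\,dx\Big|\lesssim\varepsilon N^{2-r-1/4}\log N+\varepsilon N^{-r}.
\]
This implies \eqref{goal} and completes the proof of Proposition \ref{density}. \qed

\section{Lipschitz waves in two dimensions $(s<1+\frac1p)$}\label{sec2d}

For $d=2$ the invariant tori divide each energy surface. The distribution function can then be continued by constants across the gaps, and only simple poles appear.

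\begin{proof}[Proof of Theorem \ref{thm2}]
As before, take $c=0$ and replace $f_0$ by $G+\beta_0\mathcal M$, with $0\leq G\in C_0^\infty$ and $\beta_0=1-\int G>0$. We may then assume $s>1$. Let $\chi_0$ be a radial cut-off equal to one near the origin. The function $(G-G(0))\chi_0(v/\lambda)$ is $O(\lambda^{1+2/p-s})$ in $W^{s,p}$ as $\lambda\to0$. So we may also assume
\[
G(v)=b_0(\tfrac12|v|^2)+g_0(\tfrac12|v|^2,\arg v).
\]
Here $b_0\geq0$ is smooth, constant near $0$ and zero for large arguments, and $0\leq g_0\in C_0^\infty((0,\infty)\times S^1)$. For $f_0=\mathcal M$, take $b_0=g_0=0$.

We use \eqref{scales} with $\alpha\in((s-1)p,1)$. Write $e_\vartheta=(\cos\vartheta,\sin\vartheta)$, and let $\mathcal C_1=\{\vartheta:e_\vartheta\in\mathcal C\}$. For $k\in\mathcal P$, choose $\vartheta_k$ with $k\cdot e_{\vartheta_k}=0$. The complement of $\mathcal C_1$ is the union of the gaps $\{|\sin(\vartheta-\vartheta_k)|<\delta_k\}$.

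\medskip\noindent\emph{Step 1: a staircase profile.}
The numbers
\[
m^0_k=\mathrm{p.v.}\iint\partial_\vartheta g_0\,\cot(\vartheta-\vartheta_k)\,\frac{d\vartheta\,dE}{2E}
\]
are bounded uniformly in $k$. Let $\mathcal P_0\subset\mathcal P$ be a finite set containing the directions of all $k_j$ and all $k\in\mathcal P$ with $|k|^2\leq1+\sup_l|m^0_l|$. Fix $\chi\in C_0^\infty(0,\infty)$ with $\int\chi\,dE/E=1$. For $\mu$ in a bounded subset of $\R^{\mathcal P_0}$, put
\[
q_0=\partial_\vartheta g_0+\frac{\chi(E)}{\log\Gamma}\sum_{k\in\mathcal P_0}\mu_k\,\mathrm{sgn}(\vartheta-\vartheta_k)\,\one_{\Gamma^{-2}<|\vartheta-\vartheta_k|<\Gamma^{-1}} .
\]
Let $\bar q(E)$ be the mean of $q_0(E,\cdot)$ over $\mathcal C_1$. It is $O(\Gamma^{-1})$, as are its derivatives. Define
\[
q=\one_{\mathcal C_1}(q_0-\bar q),\qquad
g(E,\vartheta)=g_0(E,0)+\int_0^\vartheta q(E,\vartheta')\,d\vartheta' .
\]
Then $g$ is periodic in $\vartheta$, Lipschitz, affine in $\mu$, and supported in a fixed compact range of $E>0$.

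As $\Gamma\to\infty$, the functions $g-g_0$ and $\partial_E(g-g_0)$ tend to zero uniformly and stay bounded in $W^{1,\infty}$. The function $\partial_\vartheta(g-g_0)=q-\partial_\vartheta g_0$ is bounded, and tends to zero in $L^1$ and in $[\,\cdot\,]_\alpha$, as in Step 4 of Section \ref{secweight}. By \eqref{besov}, $g\to g_0$ in $W^{s,p}$. If $g_0=0$, then $g\to0$ in $W^{1,\infty}$ as well.

\medskip\noindent\emph{Step 2: the dispersion relation.}
For $k\in\mathcal P$ put
\[
n_k=\iint q\,\cot(\vartheta-\vartheta_k)\,\frac{d\vartheta\,dE}{2E},
\]
and give $n_k$ the same value on the whole line of $k$. Setting $\mu_k=0$ for $k\notin\mathcal P_0$, we claim that for $k\in\mathcal P$, as $\Gamma\to\infty$,
\begin{equation}\label{nk}
n_k=m_k^0+\mu_k+o(1)\quad(|k|\leq\Gamma^{1/2}),\qquad
|n_k|\lesssim\log|k|\quad(|k|\geq\Gamma^{1/2}),
\end{equation}
uniformly in $k$. The second bound holds because $q$ is bounded and $\int_{\mathcal C_1}|\cot(\vartheta-\vartheta_k)|\,d\vartheta\lesssim\log(\Gamma|k|)$.

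For the first, begin by integrating $q_0$ over the complement of the gap of $k$, which is symmetric about the poles. The term $\partial_\vartheta g_0$ gives $m^0_k+o(1)$, and the layer of $k$ gives $\mu_k+o(1)$. By \eqref{angle}, $\vartheta_l$ is at distance $\gtrsim(|k||l|)^{-1}$ from the poles when $l\neq k$. This is much larger than $\delta_l$, and also much larger than $\Gamma^{-1}$ when $l\in\mathcal P_0$. So the other layers contribute $O(|k|\Gamma^{-1})$, and removing the other gaps changes the integral by $O(|k|\sum_l|l|\delta_l)$. The term $\bar q$ contributes $O(\Gamma^{-1}\log\Gamma)$. This proves \eqref{nk}.

Let
\[
\beta(\mu)=1-2\pi\int_0^\infty b_0\,dE-\iint g\,d\vartheta\,dE=\beta_0+o(1),
\]
and put
\[
m_k(\mu)=n_k-2\pi b_0(0)-\beta(\mu).
\]
By \eqref{nk}, for large $\Gamma$ the map $\mu\mapsto(m_k(\mu))_{k\in\mathcal P_0}$ is invertible. There is $\mu^*$, bounded uniformly in $\Gamma$, such that $m_k(\mu^*)=|k_j|^2$ on the line of $k_j$ and $m_k(\mu^*)=0$ on the other lines of $\mathcal P_0$. On all remaining lines, $m_k(\mu^*)\leq n_k<|k|^2$. So condition (c) of Lemma \ref{fixed} holds. We fix a large $\Gamma$.

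\medskip\noindent\emph{Step 3: solutions of the Vlasov equation.}
Choose an annulus $\Omega$ that contains, in its interior, all velocities whose kinetic energy lies in the range supporting $g$. Choose $R$ and $\gamma$ so that $\mathcal D$ contains every $\omega\in\Omega$ with $\arg\omega\in\mathcal C_1$. Let $\vartheta(x,v)$ be the argument of the $\omega$-component of $\Phi^{-1}(x,v)$. Define
\[
f^\mu_U=b_0(H)+g(H,\vartheta(x,v))+\beta\,\frac{e^{-H}}{\iint e^{-H}},
\]
where $\beta=\beta(\mu)+O(\|U\|_{H^r})$ is chosen to make the mass one. This function is Lipschitz and affine in $\mu$.

It solves \eqref{steady}. Indeed, the derivative of $g(H,\vartheta)$ along the flow is $q\,\dot\vartheta$ almost everywhere. Where $\vartheta\notin\mathcal C_1$ we have $q=0$. Where $\vartheta\in\mathcal C_1$, the point lies on an invariant torus and $\dot\vartheta=0$.

As $\|U\|_{H^r}\to0$, the coordinates $(x,H,\vartheta)$ converge in $C^2$ to $(x,\frac12|v|^2,\arg v)$ on $\T^2\times\Omega$. By Step 1, if $\Gamma$ was chosen large and $U$ is small, then $f^\mu_U$ lies in the set $\mathcal S$ used for Theorem \ref{thm1}. We add to $\mathcal S$ a uniform Lipschitz bound and, if $f_0=\mathcal M$, the condition $\|f-\mathcal M\|_{W^{1,\infty}}\leq\kappa/2$.

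\medskip\noindent\emph{Step 4: the density.}
It remains to check (a) and (b) of Lemma \ref{fixed}. Write $\varepsilon=\|U\|_{H^r}$. The densities of the first and last terms of $f^\mu_U$ are smooth functions of $U$. They satisfy (b), and contribute $-2\pi b_0(0)-\beta(\mu)$ to the multiplier in (a).

Let $\rho_g$ be the density of the middle term. At fixed $x$ we have $dv=dE\,d(\arg v)$ with $E=H$. Write $\arg v=\vartheta+\Theta(x,E,\vartheta)$. An integration by parts in $\vartheta$ gives
\[
\rho_g(x)=\iint g\,d\vartheta\,dE-\iint q\,\Theta(x,E,\vartheta)\,d\vartheta\,dE .
\]
The function $\mathcal E(\omega)=\int H\circ\Phi\,d\theta$ equals $\frac12|\omega|^2+O(\varepsilon)$ in $C^1$. For $\omega\in\mathcal D$ it is the energy of the torus with frequency $\omega$. So for $\vartheta\in\mathcal C_1$, the pair $(E,\vartheta)$ determines a single torus, by $\arg\omega=\vartheta$ and $\mathcal E(\omega)=E$. That torus is the graph of $V_\omega=(\omega+Du)\circ h^{-1}$, and $\Theta=\Theta_\omega(x)$ is the angle from $\omega$ to $V_\omega(x)$. Changing variables,
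\begin{equation}\label{rhog}
\rho_g=\text{const}-\int F_1(\omega)\,\Theta_\omega\,d\omega,\qquad
F_1=q(\mathcal E(\omega),\arg\omega)\,\frac{\partial_{|\omega|}\mathcal E}{|\omega|}.
\end{equation}
The function $F_1$ is uniformly bounded and supported in $\mathcal D$.

Let $\omega^\perp$ be $\omega$ rotated by $\pi/2$. Then $\Theta_\omega=\omega^\perp\cdot Du/|\omega|^2+O(\varepsilon^2)$. By \eqref{uhat}, its $k$-th Fourier coefficient is
\[
-\hat U_k\,|\omega|^{-2}\cot(\arg\omega-\vartheta_k)+O(\varepsilon^2).
\]
Hence $(\hat\rho_g)_k=n_k\hat U_k+O(\varepsilon^2)$, which proves (a).

For (b) we use the notation of Section \ref{secdensity}. Put $V^\flat=(\omega+Du^\flat)\circ(h^\flat)^{-1}$, and let $\Theta^\flat$ be the angle from $\omega$ to $V^\flat$. The function $\varepsilon^{-1}(\Theta^\flat\circ h^\flat)\det A$ is slow, so $\int\zeta\,\Theta^\flat\,dx$ is negligible by \eqref{nonstat}. Since $h=h^\flat+Aw$ and $(\nabla V^\flat\circ h^\flat)A=DA$,
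\[
(V_\omega-V^\flat)\circ h=D(Aw)-(DA)w+O(|u^\sharp|^2)=A\,Dw+O(|u^\sharp|^2).
\]
Substituting $x=h(\theta)$, we get, up to negligible terms,
\[
\int\zeta\,\Theta_\omega\,dx=\int\zeta(h^\flat)\,\nu\cdot Dw\,d\theta,\qquad
\nu=\det A\;\frac{A^T(\omega+Du^\flat)^\perp}{|\omega+Du^\flat|^2}.
\]
The function $\nu$ is slow. We cut it off smoothly near $\omega=0$, away from $\Omega$. Put $X_1=\Pi\big(\zeta(h^\flat)P^{-1}\nu\big)$. By \eqref{nonstat} and \eqref{weq},
\[
\int\zeta\,\Theta_\omega\,dx=-\int X_1\cdot D^{-1}Y\,d\theta+\text{negligible}.
\]
This expression has only simple poles, and $\|\partial^\beta_\omega X_1\|\lesssim N^{|\beta|}$ for $|\beta|\leq2$. Apply \eqref{pole} with $j=1$ to $F_1$, and use \eqref{rhog} and \eqref{XY}. The result is
\[
\Big|\int\rho_g\,\zeta\,dx\Big|\lesssim\varepsilon N^{1-r}\log N .
\]
This is stronger than \eqref{goal}, so (b) holds. Lemma \ref{fixed} completes the proof.
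\end{proof}

\end{document}
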